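\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{ques}[thrm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\EE{\mathbb E}
\def\X{\mathcal X}
\def\cP{\mathcal P}
\def\cH{\mathcal H}
\def\cA{\mathcal A}

\begin{document}

\title{Subexponential Mordell--Lang for very general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many points of a curve can lie in a subgroup of rank $r$ of its Jacobian. The uniform Mordell--Lang theorem gives a bound which is exponential in $r$. We show that for a very general complex curve of genus $g\geq 3$ the number is at most $\exp(c(g)(r+1)^{11/12})$. The proof regards the N\'eron--Tate height as a divisor class on a surface and applies the Hodge--Riemann relations to the self-product of the curve.
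\end{abstract}
\maketitle

\section{Introduction}

A curve $X$ of genus $g\ge 2$ meets a subgroup of finite rank $r$ of its Jacobian in finitely many points. Mazur \cite{Maz86} asked whether their number can be bounded in terms of $g$ and $r$ alone. By work of Dimitrov--Gao--Habegger \cite{DGH21} and K\"uhne \cite{Kuh21} the answer is yes, with a bound $c(g)^{r+1}$. In this paper we are concerned with the problem which this leaves open: is the exponential growth in $r$ necessary?

The exponential has a simple source. The inequalities of Mumford \cite{Mum65} and Vojta \cite{Voj89} say that the points of $X$ are well separated in an $r$-dimensional Euclidean space, and one concludes by a packing argument. Sharper separation lowers the base of the exponential. The best result that we know of is that of Yu--Yuan--Zhou \cite{YYZ26}, in which the base tends to $1$ as $g\to\infty$. For curves which are not defined over $\overline\QQ$ there are also the differential-algebraic bounds of Buium \cite{Bui93} and the explicit bounds of Yu \cite{Yu23}. For a fixed curve all of these are at least exponential in $r$, and to our knowledge no curve was known to satisfy a subexponential bound.

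\subsection*{Very general curves}

We call a complex curve {\em very general} if its moduli point lies on no proper subvariety of $M_g$ defined over $\overline\QQ$. For such curves of genus at least three, the exponential growth is not necessary.

\begin{thrm}\label{main}
For every $g\ge 3$ there is a constant $c(g)$ with the following property. Let $X$ be a very general curve of genus $g$, let $P_0\in X$, and let $\Gamma\subset \mathrm{Jac}(X)(\CC)$ be a subgroup with $r=\dim_\QQ \Gamma\otimes\QQ<\infty$. Then
$$
\#\{P\in X(\CC) : P-P_0\in\Gamma\}\le \exp\big(c(g)\,(r+1)^{11/12}\big).
$$
\end{thrm}

Only the curve is required to be general; the point $P_0$ and the group $\Gamma$ are arbitrary. The algebraic closure of a complex function field is abstractly isomorphic to $\CC$, so we also obtain:

\begin{cor}
Consider a family of curves of genus $g\ge 3$ over a complex variety which dominates $M_g$. If its Mordell--Weil group has rank $r$, then it has at most $\exp(c(g)(r+1)^{11/12})$ rational sections.
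\end{cor}

We do not settle the problem for all curves. In particular, the method says nothing about genus two or about curves over $\overline\QQ$, and we do not expect the exponent $11/12$ to be optimal (see Section \ref{questions}).

\subsection*{Quadratic equations}

A very general curve can be spread out over a projective surface $S$ in such a way that its Jacobian does not degenerate. A point of the Jacobian then has a class $u\in H^1(S,V)$, where $V$ is the local system with fibre $H^1(X,\RR)$. Its square has coefficients in $V\otimes V$, the middle K\"unneth component of $H^2(X\times X)$. The component of the square along the class of the diagonal is the height of the point. We denote the remaining component by $\zeta(u,u)$.

For points of the curve, $\zeta(u,u)$ is an affine function of $u$, up to a correction from the singular fibres. So these points satisfy a system of quadratic equations. This alone is not enough.

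\begin{exmple}
The $n-1$ quadrics $u_i^2=u_{i+1}^2$ have $2^n$ solutions on the unit sphere of $\RR^n$, and exponentially many of them can be chosen at mutual angles of at least $60^\circ$.
\end{exmple}

The Hodge--Riemann relations rule out this behaviour: they prevent $\zeta$ from being concentrated on few equations.

\begin{thrm}\label{introspectral}
Consider a principally polarized abelian scheme over a smooth projective surface $S$, with Zariski dense monodromy in the symplectic group. Let $E\subset H^1(S,V)$ be a space of dimension at most $n$ spanned by classes of sections, normed by the height with respect to a nef class $h$ with $h^2=1$. Then the singular values $\sigma_i$ of $\zeta$ on $E\otimes E$ satisfy
$$\sum\sigma_i^2\le 2n^2\qquad\text{and}\qquad \sum \sigma_i^6\le (5n)^3.$$
\end{thrm}

We prove this in Section \ref{hrsec}, where the norms are defined. In Section \ref{quadsec} we study the solutions of any system of quadrics satisfying such bounds. Section \ref{singsec} deals with the singular fibres, and Section \ref{countsec} contains the count.

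Several ingredients have precedents. The description of $\zeta(u,u)$ on the curve is a form of the relations studied by Morita and Hain--Reed \cite{HR01}, and its positivity is the mechanism behind Zhang's inequality for Gross--Schoen cycles over function fields \cite{Zha10}. The use of the trace of a cube in Theorem \ref{introspectral} is borrowed from the counting of triangles in spectral graph theory. The Gaussian shift in Section \ref{quadsec} comes from the proof of the dual Sudakov inequality \cite[\S3.3]{LT91}; see \cite{Lat06} for its use with tensors and \cite{Eld18} for the related notion of gradient complexity.

\section{Background}

\subsection{Lorentzian inequalities}

\begin{lem}\label{lorentz}
Let $a,b,c,\lambda$ lie in the closed positive cone of a real quadratic space of signature $(1,*)$, with $\lambda^2=1$. Then
\begin{enumerate}[(1)]
\item $a^2\,(b\cdot c)\le 2(a\cdot b)(a\cdot c)$;
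\item $\sqrt{(a\cdot\lambda)(b\cdot c)}\le\sqrt{(b\cdot\lambda)(a\cdot c)}+\sqrt{(c\cdot\lambda)(a\cdot b)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $a^2=1$. The projections of $b$ and $c$ to the definite space $a^\perp$ have lengths at most $a\cdot b$ and $a\cdot c$, and we apply Cauchy--Schwarz.

(2) We may assume that $a,b,c$ have product $1$ with $\lambda$. Then $a-b$ lies in the definite space $\lambda^\perp$, and
\begin{equation}\label{klein}
2\,a\cdot b=|a-b|^2+a^2+b^2 .
\end{equation}
So $\sqrt{2\,a\cdot b}$ is the Euclidean distance between $(a-\lambda,\sqrt{a^2}\,e_a)$ and $(b-\lambda,\sqrt{b^2}\,e_b)$, where $e_a,e_b,e_c$ are auxiliary orthonormal vectors. The claim is the triangle inequality.
\end{proof}

\subsection{A complete family}

Fix $g\ge3$. We write $\lambda$ for the first Chern class of the Hodge bundle, on any base.

\begin{lem}\label{family}
There is a smooth projective surface $B$ and a family $\pi:\X\to B$ of stable curves of genus $g$ of compact type, with level $3$ structure, such that:
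\begin{enumerate}[(1)]
\item $\X$ is smooth. The singular fibres lie over a smooth curve $\delta\subset B$, and each consists of two smooth components, of genus $1$ and $g-1$.
\item The period map is generically finite and contracts every component of $\delta$.
\item The monodromy group has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$.
\item The image of $B$ lies in no proper subvariety of $M_g$ defined over $\overline\QQ$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be the fine moduli space of curves of compact type with symplectic level $3$ structure. It is smooth and connected of dimension $3g-3$, and its period map is proper and generically finite. Embed the closure $Z$ of the image in the Satake compactification by a multiple of $\lambda$. The boundary of $Z$ parametrizes products of Jacobians of total dimension less than $g$, so it has dimension at most $3g-6$. The singular curves described in (1) have image of dimension $3g-5$, and all other singular curves have image of dimension at most $3g-6$.

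Let $B\subset M$ be the preimage of a very general linear section of $Z$ of codimension $3g-5$. Then $B$ is projective and satisfies (2) and (4). By Bertini's theorem it is smooth and transverse to the divisor of singular curves, which gives (1). By \cite[Theorem 1.1]{FL81} it is irreducible and $\pi_1(B)\to\pi_1(M)$ is surjective, which gives (3).
\end{proof}

We fix this family once and for all. Constants may depend on it, and hence only on $g$. Let $K=\CC(B)$. A very general curve $X$ and the geometric generic fibre of $\pi$ give embeddings of $\QQ(M_g)$ into $\CC$ and $\overline K$. Both fields are algebraically closed, of the same transcendence degree over $\QQ(M_g)$, so there is an isomorphism $\CC\cong\overline K$ which identifies the two curves. We may therefore prove Theorem \ref{main} for $X=\X_{\overline K}$.

Let $\cP\subset X(\overline K)$ be a non-empty finite set of points with $P-P_0\in\Gamma$, and put $n=r+1$. Our goal is to bound $|\cP|$. Choose a smooth projective surface $S$, generically finite over $B$, such that every $P\in\cP$ is a $B$-morphism $S\to\X$. No constant will depend on $\cP$ or $S$. We use the same letters for classes on $B$ and their pullbacks, and we rescale all intersection numbers on $S$ by one positive factor so that
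$$\lambda^2=1.$$

\subsection{Heights}

Let $J\to B$ be the Jacobian, an abelian scheme. Let $V=R^1\pi_*\RR$, identified with its dual by the polarization $\psi$. The exponential sequence attaches to a section of $J$ over $S$ a real class of type $(1,1)$ in $H^1(S,V)$, additively in the section. The map $y\mapsto(2g-2)y-\omega_X$ extends to a morphism $\X\to J$. Let $v\in H^1(\X,\pi^*V)$ be its class divided by $2g-2$, and put
$$
v_P=P^*v,\qquad E=\mathrm{span}\{v_P:P\in\cP\}\subset H^1(S,V).
$$
Then $\dim E\le n$. For $u,w\in E$ define divisor classes on $S$ by
$$
\theta(u,w)=\psi(u\cup w),\qquad \theta(u)=\theta(u,u),\qquad \Theta_P=\theta(v_P)+\lambda .
$$
The form $\theta$ is symmetric. We take the sign of $\psi$ for which $\theta(u)$, for a section $u$, is the pullback of twice the symmetric rigidified theta class. Thus $\theta(u)$ is nef for all $u\in E$. It is non-zero for $u\neq0$, by the Hodge--Riemann relations on $H^1(S,V)$. The degree of $\theta(u)$ on a curve in $S$ is the N\'eron--Tate height over that curve, up to a fixed factor. For a nef class $h$ we write
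$$|u|_h^2=\theta(u)\cdot h .$$
This is a Euclidean norm if $h^2>0$.

\begin{lem}\label{square}
There is a constant $c_0$ such that $\theta(v_P)^2\le c_0\,\Theta_P\cdot\lambda$ for all $P\in\cP$.
\end{lem}

\begin{proof}
Let $A$ be ample on $B$. The class $\psi(v\cup v)$ on $\X$ is nef and $\pi$-ample, so $H=\psi(v\cup v)+A$ is ample. Fix two distinct irreducible surfaces in a large multiple of $H$ which are finite over $B$, and a constant $C$ such that $CA-H$ is ample on both. One of them is different from $P(S)$, so $(CA-H)\cdot H\cdot P(S)\ge0$. Hence
$$\theta(v_P)^2\le(\theta(v_P)+A)^2\le C\,(\theta(v_P)+A)\cdot A.$$
Since $\lambda$ is big on $B$, the class $C'\lambda-A$ is effective for some $C'$, and the lemma follows.
\end{proof}

\subsection{Gap principles}

We use two known results. Let $Y$ be a non-isotrivial smooth curve of genus $g\ge2$ over a function field $F$ of one variable in characteristic zero. Let $\hat h$ be the N\'eron--Tate height and $\langle\,,\rangle$ its bilinear form, and write $\bar y=(2g-2)y-\omega_Y$.

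\begin{thrm}[Yuan {\cite[Theorem 1.1]{Yua21}}]\label{yuan}
There are $c,c'>0$ depending only on $g$ such that for every $y\in Y(\overline F)$, at most $c'$ points $y'\in Y(\overline F)$ satisfy $\hat h(y'-y)\le c\,(h_{\mathrm{Fal}}(Y)+\hat h(\bar y))$.
\end{thrm}

\begin{thrm}[Vojta {\cite{Voj89}}; see \cite{Yu23} for an explicit form]\label{vojta}
There are $c>1$ and $\kappa<1$ depending only on $Y/F$ such that any $y,y'\in Y(\overline F)$ with $c\le \hat h(\bar y)\le\hat h(\bar y')/c$ satisfy $\langle\bar y,\bar y'\rangle\le\kappa\,\hat h(\bar y)^{1/2}\hat h(\bar y')^{1/2}$.
\end{thrm}

\begin{cor}\label{gap}
There are positive constants $c_1,c_2,c_3,\alpha,R_0$ with the following properties.
\begin{enumerate}[(1)]
\item For every nef class $h$ on $S$ and every $P\in\cP$, at most $c_2$ points $P'\in\cP$ satisfy $|v_P-v_{P'}|_h^2<c_1\,\Theta_P\cdot h$.
\item Call $P$ {\em large} if $|v_P|_\lambda^2\ge R_0$, and put $\hat v_P=v_P/|v_P|_\lambda$. For every large $P$, at most $c_3$ large points $P'$ satisfy $|\hat v_P-\hat v_{P'}|_\lambda\le\alpha$.
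\end{enumerate}
\end{cor}

\begin{proof}
(1) The inequality is open and homogeneous in $h$, so we may assume that $h$ is very ample. On a general curve of class $h$ the points of $\cP$ remain distinct, and the Faltings height is the degree of $\lambda$, which is positive. Apply Theorem \ref{yuan} over this curve.

(2) A general pencil in a multiple of $\lambda$ presents $K$ as a function field of one variable over $\CC(t)$, with height proportional to $|\cdot|_\lambda^2$. If $\alpha$ is small, Theorem \ref{vojta} shows that the norms $|v_{P'}|_\lambda$ in question agree up to a bounded factor. Divide these points into boundedly many classes in which the norms agree up to a factor $1+\alpha$. For small $\alpha$, each class has at most $c_2$ elements by (1).
\end{proof}

\section{The Hodge--Riemann relations}\label{hrsec}

\subsection{Products of sections}

Let $\psi^\vee=\sum(a_i\otimes b_i-b_i\otimes a_i)\in V\otimes V$, where $a_i,b_i$ is a symplectic basis. Up to sign, this is the middle K\"unneth component of the diagonal of $X$. Pairing with $\psi^\vee$ under $\psi\otimes\psi$ is the contraction $\psi$, and $\psi(\psi^\vee)=2g$. So there is an orthogonal decomposition
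$$V\otimes V=\RR\psi^\vee\oplus W,\qquad W=\ker\psi.$$
On $H^2(S,V\otimes V)$ consider the symmetric form $[a,b]=-\int_S(\psi\otimes\psi)(a\cup b)$.

By a theorem of Deligne \cite[\S2]{Zuc79}, the cohomology of a compact K\"ahler manifold with coefficients in a polarized variation of Hodge structure satisfies the Hodge--Riemann relations. Thus $[\,,]$ is definite on the real primitive classes of type $(2,2)$. The sign is positive, as for the constant summand $\RR\psi^\vee$, where this is the Hodge index theorem. By Lemma \ref{family}(3) we have $H^0(S,W)=H^4(S,W)=0$, so all of $H^2(S,W)$ is primitive. Hence the space $\cH$ of real $(2,2)$-classes in $H^2(S,W)$ is Euclidean. We denote its norm by $\|\cdot\|$.

For $u,w\in E$ put $\zeta'(u,w)=u\cup w-\theta(u,w)\psi^\vee/2g\in\cH$. Since classes of degree one anticommute,
\begin{equation}\label{gram}
[\zeta'(u,w),\zeta'(u',w')]=\theta(u,u')\cdot\theta(w,w')+\tfrac1{2g}\,\theta(u,w)\cdot\theta(u',w').
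\end{equation}
Let $\zeta(u,w)=\frac12(\zeta'(u,w)+\zeta'(w,u))$ and $\zeta(u)=\zeta(u,u)$. Then
\begin{align}
[\zeta(u),\zeta(w)]&=\theta(u,w)^2+\tfrac1{2g}\,\theta(u)\cdot\theta(w),\label{diag}\\
2\|\zeta(u,w)\|^2&=\theta(u)\cdot\theta(w)+(1+\tfrac1g)\,\theta(u,w)^2.\label{offdiag}
\end{align}
In particular $\|\zeta(u)\|^2=(1+\frac1{2g})\theta(u)^2$. If $h$ is nef and $h^2=1$, then Lemma \ref{lorentz}(1) and the Hodge index theorem give
\begin{equation}\label{bounded}
\|\zeta(u,w)\|\le2|u|_h|w|_h .
\end{equation}

\begin{lem}\label{three}
For $u,w\in E$ we have $\theta(u)\cdot\theta(w)\le4\big(\theta(u)^2+\theta(w)^2+\theta(u+w)^2\big)$.
\end{lem}

\begin{proof}
Eliminating $\theta(u,w)^2$ from \eqref{diag} and \eqref{offdiag} gives
$$
\Big(1-\frac{g+1}{2g^2}\Big)\theta(u)\cdot\theta(w)=\tfrac12\|\zeta(u+w)-\zeta(u)-\zeta(w)\|^2-(1+\tfrac1g)[\zeta(u),\zeta(w)].
$$
The coefficient on the left is at least $\frac79$. The right side is at most $(\frac32+\frac23)\cdot\frac76$ times $\theta(u)^2+\theta(w)^2+\theta(u+w)^2$.
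\end{proof}

\subsection{Singular values}

We write $\|\cdot\|_p$ for Schatten norms. The following is Theorem \ref{introspectral}. Its proof does not use the curves.

\begin{prop}\label{spectral}
Let $h$ be nef with $h^2=1$, give $E$ the norm $|\cdot|_h$, and regard $\zeta$ as a linear map $E\otimes E\to\cH$. Then $\|\zeta^*\zeta\|_1\le2n^2$ and $\|\zeta^*\zeta\|_3\le5n$.
\end{prop}

\begin{proof}
Since $\zeta$ is $\zeta'$ composed with an orthogonal projection, it suffices to treat $\zeta'$. Choose an orthogonal basis $f_i$ of $h^\perp\subset N^1(S)_\RR$ with $f_i^2=-1$, and write
$$\theta(u,w)=\langle u,w\rangle h+\sum_i\langle A_iu,w\rangle f_i$$
with $A_i$ symmetric. On $E\otimes E=\mathrm{End}(E)$ consider the symmetric operators $\Psi=\sum A_i\otimes A_i$ and $\Omega:Z\mapsto\tr(Z)\,\mathrm{id}$. The operator $\Omega$ is positive semidefinite, of rank at most one and norm at most $n$. By \eqref{gram},
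$$\|\zeta'(Z)\|^2=\langle Z,Z\rangle-\langle\Psi Z,Z\rangle+\tfrac1{2g}\Big(\tr(Z)^2-\sum_i\langle A_i,Z\rangle^2\Big),$$
and therefore
$$0\le\zeta'^*\zeta'\le1-\Psi+\Omega .$$
As $\tr\Psi=\sum\tr(A_i)^2\ge0$, the first bound follows.

The same inequality shows that all eigenvalues of $\Psi$ are at most $1$, except possibly one which is at most $n+1$. On the other hand,
$$\tr\Psi^3=\sum_{i,j,l}\tr(A_iA_jA_l)^2\ge0 .$$
So the negative eigenvalues contribute no more to $\|\Psi\|_3^3$ than the positive ones, and $\|\Psi\|_3^3\le2(n^2+(n+1)^3)\le18n^3$. Thus $\|\zeta'^*\zeta'\|_3\le n^{2/3}+18^{1/3}n+n\le5n$.
\end{proof}

\subsection{The equations of the curve}

Near each component of $\delta$ the local system $V$ is constant and splits as $V_1\oplus V_2$, where $V_1$ comes from the elliptic component. Write $\psi^\vee=\psi_1^\vee+\psi_2^\vee$ accordingly, and let $\tau=\psi_1^\vee-\psi^\vee/g$ be the $W$-component of $\psi_1^\vee$. It is a Hodge class along $\delta$, and
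$$(\psi\otimes\psi)(\tau,\tau)=2e,\qquad\text{where } e=1-\tfrac1g .$$

On $S$ write $\delta=\sum m_iD_i$ with $D_i$ irreducible. The $D_i$ are contracted by a generically finite morphism, so their intersection matrix is negative definite. Every real combination $D$ of the $D_i$ gives a Gysin class $\tau D\in\cH$.

Over $D_i$ the Jacobian is a constant product of two polarized abelian varieties. Hence $\theta(u,w)\cdot D_i=p_i(u,w)+p'_i(u,w)$, where $p_i$ and $p_i'$ are the positive semidefinite forms on $E$ given by the heights in the two factors. Directly from the definitions,
\begin{equation}\label{local}
\|\tau D\|^2=-2e\,D^2,\qquad [\zeta(u,w),\tau D_i]=-e\,p_i(u,w)+\tfrac1g\,p_i'(u,w).
\end{equation}

\begin{prop}\label{equation}
There is a subspace $\mathcal R\subset\cH$ of dimension at most $n+1$, and for each $P\in\cP$ a divisor $D_P$ with $0\le D_P\le\delta$, such that $\zeta(v_P)+\tau D_P\in\mathcal R$.
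\end{prop}

\begin{proof}
Let $\mathcal E\subset\X$ be the divisor swept out by the elliptic components of the singular fibres. Let $z\in H^2(\X,\pi^*W)$ be the $W$-component of $v\cup v$. On each fibre $v$ restricts to the tautological class. So the integral of $z$ is $0$ over a smooth fibre, $\tau$ over an elliptic component, and $-\tau$ over a component of genus $g-1$. The divisor $\mathcal E$ has degrees $0$, $-1$ and $1$ on these curves. Thus $z+\tau\mathcal E$ vanishes on every fibre.

In the Leray spectral sequence this class therefore has an image $c\in H^1(B,V\otimes W)$. The class $\psi(v\cup\pi^*c)$, obtained by contracting the two factors $V$, also vanishes on the fibres and has image $\pm c$. Hence
$$z+\tau\mathcal E=\pm\psi(v\cup\pi^*c)+\pi^*z_0$$
for some $z_0\in H^2(B,W)$. Pull back by $P$ and set $D_P=P^*\mathcal E$. We find that $\zeta(v_P)+\tau D_P$ is the value at $v_P$ of a fixed affine function on $E$. Let $\mathcal R$ be the span of these values.
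\end{proof}

\section{Systems of quadrics}\label{quadsec}

This section involves only Euclidean spaces. Given vectors $u_i$ indexed by a finite set $T$ and a probability measure $\nu$ on $T$, we write $\xi,\xi'$ for two independent copies of the centred random vector $u_i-\EE u_i$, and $\Sigma$ for its covariance operator.

\begin{prop}\label{gauss}
For every $\eta>0$ there is a constant $C_\eta$ with the following property. Let $E$ and $\cH$ be Euclidean spaces with $\dim E\le n$, and let $q:E\otimes E\to\cH$ be symmetric, with
$$\|q(u,w)\|\le2|u||w|,\qquad\|q^*q\|_1\le2n^2,\qquad\|q^*q\|_3\le5n.$$
Let $(u_i)_{i\in T}$ be a non-empty finite family with $|u_i|\le1$ and $\|q(u_i,u_i)\|\le\eta$, and let $k\ge C_\eta n^{5/6}$. Then there is a probability measure on $T$, with all atoms at most $2e^{5k}/|T|$, such that
$$\Sigma\le k^{-1}\mathrm{id}\qquad\text{and}\qquad\EE\|q(\xi,\xi')\|^2\le6\eta .$$
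\end{prop}

In this section $e$ denotes the base of the natural logarithm.

\begin{proof}
Let $\Phi$ be the symmetrization of the four-linear form $\langle q(a,b),q(c,d)\rangle$. We write $\Phi(a)$, $\Phi(a,b)$ and $\Phi(a,b,c)$ for its contractions, which we view as a three-tensor, a symmetric operator and a vector. Tensors are given the Hilbert--Schmidt norm. For $|u|\le1$ put $q_u=q(u,\cdot)$. H\"older's inequality gives
\begin{equation}\label{hs}
\|\Phi\|^2\le\|q^*q\|_1^{1/2}\|q^*q\|_3^{3/2}\le16n^{5/2},\qquad
\|\Phi(u)\|^2\le\|qq^*\|_3\|q_uq_u^*\|_{3/2}\le20n^{5/3}.
\end{equation}

For $y=(y_1,\dots,y_5)\in E^5$ define
$$M_y=\Phi(y_4,y_5),\qquad F_y=\Phi(y_1,y_2,y_3)-M_y(y_1+y_2+y_3).$$
Take $y_j=u+\gamma_j$, where $\gamma_1,\dots,\gamma_5$ are independent centred Gaussian vectors with covariance $k^{-1}\mathrm{id}$. Then
\begin{align*}
M_y-\Phi(u,u)&=\Phi(u,\gamma_4+\gamma_5)+\Phi(\gamma_4,\gamma_5),\\
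F_y+3M_yu-\Phi(u,u,u)&=(\Phi(u,u)-M_y)(\gamma_1+\gamma_2+\gamma_3)\\
&\qquad+\sum_{j<l\le3}\Phi(u,\gamma_j,\gamma_l)+\Phi(\gamma_1,\gamma_2,\gamma_3).
\end{align*}
The mean squared norms of these two expressions are
$$2\|\Phi(u)\|^2/k+\|\Phi\|^2/k^2\qquad\text{and}\qquad9\|\Phi(u)\|^2/k^2+4\|\Phi\|^2/k^3.$$
By \eqref{hs}, for large $C_\eta$ they are at most $\eta^2k/8$ and $\eta^2/8$. So with probability at least $3/4$ we have
\begin{equation}\label{good}
\|M_y-\Phi(u,u)\|\le\eta\sqrt k,\qquad|F_y+3M_yu-\Phi(u,u,u)|\le\eta .
\end{equation}

Let $G_u\subset E^5$ be the set of $\gamma$ such that \eqref{good} holds for both $\gamma$ and $-\gamma$. It is symmetric and has Gaussian measure at least $1/2$. Translating a symmetric set by $w$ multiplies its measure by at least $e^{-k|w|^2/2}$, because $\cosh\ge1$. Thus $G_u+(u,\dots,u)$ has measure at least $\frac12e^{-5k/2}$. By averaging, there is a single $y\in E^5$ and a subset $T'\subset T$ with $|T'|\ge\frac12e^{-5k/2}|T|$ such that \eqref{good} holds for all $u=u_i$ with $i\in T'$. As $|\Phi(u_i,u_i,u_i)|\le2\eta$, we obtain
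\begin{equation}\label{flat}
|M_y(u_i-u_j)|\le2\eta\qquad\text{for } i,j\in T'.
\end{equation}

Now choose $a\in E$ maximizing $\log\sum_{i\in T'}e^{\langle a,u_i\rangle}-|a|^2/2k$, and let $\nu$ be the measure on $T'$ with weights proportional to $e^{\langle a,u_i\rangle}$. The first derivative gives $a=k\,\EE u_i$. So $|a|\le k$, and the atoms are at most $e^{2k}/|T'|$. The second derivative gives $\Sigma\le k^{-1}\mathrm{id}$. Since $\tr\Sigma\le1$, we also have $\tr\Sigma^2\le1/k$.

By \eqref{flat}, $\tr(M_y\Sigma)=\frac12\EE\langle M_y(\xi-\xi'),\xi-\xi'\rangle\le2\eta$. With \eqref{good} this shows that for each $i\in T'$,
$$
\EE\big(2\|q(u_i,\xi)\|^2+\langle q(u_i,u_i),q(\xi,\xi)\rangle\big)=3\tr(\Phi(u_i,u_i)\Sigma)\le9\eta .
$$
The second term on the left is at least $-2\eta$, so $\EE\|q(u_i,\xi)\|^2\le6\eta$. We average over $i$, and note that centring $u_i$ can only decrease this mean square.
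\end{proof}

\section{The singular fibres}\label{singsec}

We want to apply Proposition \ref{gauss} to the equations of Proposition \ref{equation}. To do so we must discard the classes $\tau D_i$, and there may be arbitrarily many of them. We show that a definite proportion of $\zeta$ survives.

\begin{prop}\label{concentration}
For all $\epsilon>0$ and $L\ge1$ there are $\eta>0$ and $C$ with the following property. Let $h$ be nef with $h^2=1$ and let $T\subset\cP$ be non-empty. Suppose that for each $P\in T$ we are given $u_P\in E$ and $s_P\ge0$ with
\begin{equation}\label{hyp}
|u_P|_h^2\le L,\qquad s_P\,\lambda\cdot h\le L,\qquad\|\zeta(u_P)-s_P\zeta(v_P)\|\le\eta .
\end{equation}
Then there is a probability measure $\nu$ on $T$, with atoms at most $\exp(Cn^{5/6})/|T|$, such that the nef class $\theta_\nu=\EE\,\theta(u_P-u_{P'})$ satisfies $\theta_\nu^2\le\epsilon$. Here $P$ and $P'$ are independent with law $\nu$.
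\end{prop}

\begin{proof}
After rescaling $u_P$, $s_P$ and $\epsilon$ we may assume $L=1$. Give $E$ the norm $|\cdot|_h$. Recall that $e=1-1/g$.

{\bf Step 1: the quadrics.} Let $I$ index the curves $D_i$, and put
$$w_i=\eta^2\,(h\cdot\delta)(h\cdot D_i)/m_i,\qquad M=(-D_i\cdot D_j)+\mathrm{diag}(w_i).$$
The matrix $M$ is positive definite with non-positive entries off the diagonal. Hence all entries of $M^{-1}$ are non-negative.

Let $\varepsilon_i$ be the standard basis of $\RR^I$. In $\cH\oplus\RR^I$ let $\mathcal L$ be the span of the vectors $(\tau D_i,\sqrt{2ew_i}\,\varepsilon_i)$. By \eqref{local}, their Gram matrix is $2eM$. Let $q$ be $\zeta$ followed by the orthogonal projection to $(\mathcal L+\mathcal R)^\perp$. Proposition \ref{equation} gives
$$\|q(u_P,u_P)\|\le\eta+s_P\Big(2e\sum w_im_i^2\Big)^{1/2}\le\eta+2\eta\,s_P\,h\cdot\delta\le C_1\eta .$$
Here $C_1$ depends only on the family, because $\lambda$ is big on $B$ and so $h\cdot\delta$ is at most a constant times $h\cdot\lambda$.

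By \eqref{bounded} and Proposition \ref{spectral}, we may apply Proposition \ref{gauss} with $k=C_2n^{5/6}$ for any sufficiently large $C_2$. We obtain a measure $\nu$ with atoms of the required size such that
\begin{equation}\label{upper}
\Sigma\le k^{-1}\mathrm{id},\qquad\tr\Sigma\le1,\qquad\EE\|q(\xi,\xi')\|^2\le6C_1\eta .
\end{equation}
Put $\bar\theta=\EE\,\theta(\xi)=\frac12\theta_\nu$ and $y=\theta(\xi,\xi')$. By \eqref{offdiag} and \eqref{diag},
\begin{equation}\label{total}
\EE\|\zeta(\xi,\xi')\|^2=\tfrac12\bar\theta^2+\tfrac12(1+\tfrac1g)\EE y^2,\qquad
\EE y^2+\tfrac1{2g}\bar\theta^2=\|\EE\zeta(\xi)\|^2\ge0 .
\end{equation}
We now estimate what is lost in passing from $\zeta$ to $q$.

{\bf Step 2: the projection to $\mathcal L$.} For two families $a=(a_i)$ and $b=(b_i)$ of symmetric forms on $E$, put
$$(a,b)=\EE\sum_{i,j}(M^{-1})_{ij}\,a_i(\xi,\xi')\,b_j(\xi,\xi')=\sum_{i,j}(M^{-1})_{ij}\tr(a_i\Sigma\,b_j\Sigma).$$
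This is non-negative when all the forms are positive semidefinite. In particular $(p,p')\ge0$. By \eqref{local}, the projection of $\zeta(\xi,\xi')$ to $\mathcal L$ has mean squared norm
\begin{equation}\label{lossone}
\tfrac1{2e}\big(ep-\tfrac1gp',\,ep-\tfrac1gp'\big)\le\tfrac e2\,(p+p',p+p').
\end{equation}

To bound the right side, give $N^1(S)_\RR\oplus\RR^I$ the Lorentzian form which is minus the standard form on $\RR^I$. The vectors $(D_i,\sqrt{w_i}\,\varepsilon_i)$ have Gram matrix $-M$. Let $y_\perp$ and $h_\perp$ be the projections of $y$ and $h$ to their orthogonal complement. Since $y\cdot D_i=(p_i+p_i')(\xi,\xi')$, we have
$$(p+p',p+p')=\EE y_\perp^2-\EE y^2 .$$
Since $M\ge\mathrm{diag}(w_i)$, and $w_i=0$ only when $h\cdot D_i=0$, we also have
$$1\le h\cdot h_\perp=h_\perp^2\le1+\sum_{w_i>0}(h\cdot D_i)^2/w_i\le1+\eta^{-2}.$$
By Lemma \ref{lorentz}(1), $0\le\theta(u)\cdot h_\perp\le2h_\perp^2|u|_h^2$ for all $u\in E$. Therefore
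\begin{equation}\label{losstwo}
\EE y_\perp^2\le\frac{\EE(y\cdot h_\perp)^2}{h_\perp^2}\le4h_\perp^2\tr\Sigma^2\le\frac{4(1+\eta^{-2})}k .
\end{equation}

{\bf Step 3: conclusion.} The orthogonal complement of $\mathcal L$ in $\mathcal L+\mathcal R$ has dimension at most $n+1$. By H\"older's inequality, the projection of $\zeta(\xi,\xi')$ to it has mean squared norm at most $k^{-2}\|\zeta^*\zeta\|_3(n+1)^{2/3}\le8/C_2^2$. Combining this with \eqref{upper}--\eqref{losstwo}, we find
$$
6C_1\eta+\frac{2(1+\eta^{-2})}{C_2}+\frac8{C_2^2}\ \ge\ \tfrac12\bar\theta^2+\EE y^2\ \ge\ \tfrac e2\,\bar\theta^2 .
$$
It remains to choose $\eta$ small and then $C_2$ large.
\end{proof}

\begin{cor}\label{criterion}
For all $\epsilon>0$ and $L,m\ge1$ there are $\eta>0$ and $C$ with the following property. Suppose that \eqref{hyp} holds, and that for each $P\in T$ at most $m$ points $P'\in T$ satisfy $\theta(u_P-u_{P'})^2<\epsilon$. Then $|T|\le\exp(Cn^{5/6})$.
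\end{cor}

\begin{proof}
Apply Proposition \ref{concentration} with $\epsilon^2/200L^2$ in place of $\epsilon$. If the bound fails for a large $C$, the atoms of $\nu$ are at most $1/2m$. Let $z$ and $z'$ be independent copies of $\theta(u_P-u_{P'})$, so that $\EE z^2\ge\epsilon/2$. As $z\cdot h\le4L$, Lemma \ref{lorentz}(1) gives $z^2(z'\cdot h)\le8L\,z\cdot z'$, and the Hodge index theorem gives $z'^2\le4L\,z'\cdot h$. Hence $\epsilon^2/4\le(\EE z^2)^2\le32L^2\theta_\nu^2$, a contradiction.
\end{proof}

\section{Counting points}\label{countsec}

The classes $\Theta_P$ may cluster near the boundary of the positive cone, so no single class $h$ will serve for all of $\cP$. To keep track of this, put
$$x_P=\frac{\Theta_P}{\Theta_P\cdot\lambda},\qquad\rho(P,P')=\sqrt{x_P\cdot x_{P'}}\quad(P\ne P'),\qquad\rho(P,P)=0.$$
By Lemma \ref{lorentz}, $\rho$ is a metric on $\cP$ of diameter at most $\sqrt2$. Using \eqref{klein} and $\Theta_P^2\ge\Theta_P\cdot\lambda$, we have
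\begin{equation}\label{depth}
(\Theta_P\cdot\lambda)^{-1}\le x_P^2\le2\rho(P,P')^2\qquad\text{for }P\neq P'.
\end{equation}

\subsection{One scale}

\begin{prop}\label{doubling}
For every $\epsilon>0$ there is a constant $C$ such that, for all $t>0$, any subset of $\cP$ of diameter at most $t$ is covered by at most $\exp(Cn^{5/6})$ balls of radius $\epsilon t$ centred in the subset.
\end{prop}

\begin{proof}
It suffices to bound a set $T$ with at least two points, whose mutual distances lie in $[\epsilon t,t]$. Choose $P_1\in T$ and let $h$ be the multiple of $h_1=x_{P_1}+t^2\lambda$ with $h^2=1$. We have $h_1^2\ge2t^2$ and $x_P\cdot h_1\le3t^2$ for $P\in T$. So, with $\epsilon_1=\epsilon^2/5$,
\begin{equation}\label{spread}
\Theta_P\cdot\Theta_{P'}\ge\epsilon_1(\Theta_P\cdot h)(\Theta_{P'}\cdot h)\qquad\text{for distinct }P,P'\in T.
\end{equation}
Let $\gamma>0$ be small in terms of $\epsilon$. After splitting $T$ in two, we are in one of the following cases.

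First suppose that $\lambda\cdot h\le\gamma\,\Theta_P\cdot h$ for all $P\in T$. Put $s_P=(\Theta_P\cdot h)^{-1}$ and $u_P=\sqrt{s_P}\,v_P$. Then \eqref{hyp} holds with $L=1$ and any $\eta$. We have $\Theta_P\cdot\lambda\le2(\Theta_P\cdot h)(\lambda\cdot h)$, so Lemma \ref{square} and \eqref{spread} give
$$\theta(u_P)^2\le2c_0\gamma,\qquad\theta(u_P)\cdot\theta(u_{P'})\ge\epsilon_1-4\gamma\quad(P\ne P').$$
For small $\gamma$, Lemma \ref{three} shows that $\theta(u_P-u_{P'})^2\ge\epsilon_1/8$ for $P\ne P'$. Corollary \ref{criterion} now applies.

Next suppose that $\lambda\cdot h>\gamma\,\Theta_P\cdot h$ for all $P\in T$. Put $s_P=s=\gamma/(\lambda\cdot h)$ and $u_P=\sqrt s\,v_P$. Again \eqref{hyp} holds with $L=1$ and any $\eta$. Let $\nu$ be any measure on $T$ with atoms at most $1/2c_2$ (note that $c_2\geq 1$), and put $\overline\Theta=s\,\EE\,\Theta_P$. By Corollary \ref{gap}(1), $\theta_\nu\cdot F\ge\frac{c_1}2\overline\Theta\cdot F$ for every nef class $F$. Taking $F=\theta_\nu$ and then $F=\overline\Theta$, and using \eqref{spread} and $s\,\Theta_P\cdot h\ge\gamma$, we get
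$$\theta_\nu^2\ge\tfrac14c_1^2\,\overline\Theta{}^2\ge\tfrac18c_1^2\epsilon_1\gamma^2 .$$
This contradicts Proposition \ref{concentration}, applied with a smaller threshold, unless $|T|\le\exp(Cn^{5/6})$.
\end{proof}

\subsection{Many scales}

The number of scales is not bounded, but we will see that only a few of them contribute substantially. Fix $P_*\in\cP$ and write $x=x_{P_*}$. Diagonalize the form $|\cdot|_x^2$ with respect to $|\cdot|_\lambda^2$. Let $\beta\in(0,\frac14)$ be a small constant, to be chosen below. For $0<t\le1$ decompose
$$E=E_t^-\oplus E_t^0\oplus E_t^+$$
according to whether the eigenvalue lies in $[0,\beta t^2]$, in $(\beta t^2,t^2/\beta)$ or in $[t^2/\beta,\infty)$. The decomposition is orthogonal for both forms. We put $h_t=x+t^2\lambda$, so that $h_t^2\ge2t^2$, and
$$N_t(u)=\theta(u)\cdot h_t=|u|_x^2+t^2|u|_\lambda^2 .$$

\begin{lem}\label{ends}
There is an absolute constant $C_0$ such that every $u\in E$, with component $u^0$ in $E_t^0$, satisfies
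$$|u|_\lambda^2\,|u|_x^2\le C_0\Big(\theta(u)^2+t^{-2}N_t(u)\big(\beta N_t(u)+N_t(u^0)\big)\Big).$$
\end{lem}

\begin{proof}
Write $u=a+u^0+b$ with $a\in E_t^-$ and $b\in E_t^+$, and put $N=N_t(u)$ and $N^0=N_t(u^0)$. Then
$$|a|_\lambda^2\le N/t^2,\qquad|a|_x^2\le\beta N,\qquad|b|_\lambda^2\le\beta N/t^2,\qquad|b|_x^2\le N.$$
It follows that $|u|_\lambda^2|u|_x^2\le|a|_\lambda^2|b|_x^2+2N(\beta N+N^0)/t^2$. Since $x\cdot\lambda=1$, Lemma \ref{lorentz} gives
$$|a|_\lambda^2|b|_x^2\le2\,\theta(a)\cdot\theta(b)+2\beta^2N^2/t^2,\qquad\theta(a)^2,\ \theta(b)^2\le2\beta N^2/t^2 .$$
Finally, $\zeta(a+b)=\zeta(u)-\zeta(u^0,2u-u^0)$. So \eqref{bounded} bounds $\theta(a+b)^2$ by a constant times $\theta(u)^2+NN^0/t^2$. We conclude by applying Lemma \ref{three} to $a$ and $b$.
\end{proof}

For $j\ge0$ let $t_j=2^{-j}$, and put
$$n_j=\dim E_{t_j}^0,\qquad\cA_j=\{P\in\cP:t_j/2<\rho(P,P_*)\le2t_j\}.$$

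\begin{lem}\label{annulus}
If $\beta$ is sufficiently small, then $|\cA_j|\le\exp(C(n_j+n^{5/6}))$ for all $j$.
\end{lem}

\begin{proof}
Write $t=t_j$ and let $\epsilon$ be a small constant. By Proposition \ref{doubling}, it suffices to show that a subset $T\subset\cA_j$ of diameter at most $2\epsilon t$ has at most $C^{n_j+1}$ elements. We may assume $|T|\ge2$. By \eqref{depth}, $x_P^2\le8\epsilon^2t^2$ for $P\in T$. So for small $\epsilon$ all points of $T$ are large, and the classes $2x_P-\theta(\hat v_P)$ are nef. By Corollary \ref{gap}(2), after shrinking $T$ by a factor of at most $c_3$, we have $|\hat v_P-\hat v_{P'}|_\lambda>\alpha$ for distinct $P,P'\in T$.

Let $u=\hat v_P-\hat v_{P'}$ be such a difference. The class $4(x_P+x_{P'})-\theta(u)$ is nef, so
$$\theta(u)\cdot x_P\le48\epsilon^2t^2,\qquad\theta(u)^2\le384\epsilon^2t^2,\qquad N_t(u)\le36t^2.$$
By Lemma \ref{lorentz}(2), for small $\epsilon$,
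$$|u|_x\ge|u|_\lambda\,\rho(P,P_*)-\sqrt{\theta(u)\cdot x_P}\ge\alpha t/4 .$$
Lemma \ref{ends} now gives
$$\alpha^4t^2/16\le C_0\big(384\epsilon^2t^2+36^2\beta t^2+36N_t(u^0)\big).$$
If $\epsilon$ and $\beta$ are small, then $N_t(u^0)\ge ct^2$ for a constant $c>0$. On the other hand, $N_t(\hat v_P)\le9t^2$. So for the norm $\sqrt{N_t}/t$, the components of the $\hat v_P$ in $E_t^0$ lie in a ball of radius $3$ and have mutual distances at least $\sqrt c$. Comparing volumes gives the bound.
\end{proof}

\begin{lem}\label{chain}
Suppose that $\beta$ is sufficiently small. If $\mathcal J$ is a set of consecutive indices with $n_j=0$ for all $j\in\mathcal J$, then $|\bigcup_{j\in\mathcal J}\cA_j|\le\exp(Cn^{5/6})$.
\end{lem}

\begin{proof}
The intervals $(\beta t_j^2,t_j^2/\beta)$ for consecutive $j$ overlap, so the decomposition $E=E^-\oplus E^+$ is the same for all $j\in\mathcal J$. Let $t$ be the largest of the $t_j$. We will move all the points to the scale $t$. The implied constants below are independent of $\beta$.

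Let $P\in\cA_j$ with $j\in\mathcal J$. Put $R=\Theta_P\cdot\lambda$ and $\kappa=\Theta_P\cdot x=R\,\rho(P,P_*)^2$. Then $1\le\kappa\le2R$ and $Rt_j^2/4\le\kappa\le4Rt_j^2$. We apply Lemma \ref{ends} to $v_P$ at the scale $t_j$ and use Lemma \ref{square} to get
$$(R-1)(\kappa-1)\le C_0(c_0R+100\beta\kappa R).$$
If $\kappa\ge4$, the left side is at least $R\kappa/4$. So $\kappa=O(1)$ for small $\beta$, and $Rt_j^2$ is bounded above and below by positive constants.

In particular, the points with $R\le R_0+1+8/\alpha$ lie in boundedly many of the $\cA_j$. By Lemma \ref{annulus} we may discard them. Let $T$ be the set of remaining points.

For $P\in T\cap\cA_j$ write $v_P=a_P+b_P$ with $a_P\in E^-$ and $b_P\in E^+$. Then
\begin{equation}\label{sizes}
|a_P|_\lambda^2\le R,\qquad|a_P|_x^2\le\beta t_j^2R=O(\beta),\qquad|b_P|_x^2=O(1),\qquad|b_P|_\lambda^2=O(\beta/t^2).
\end{equation}
Let $h$ be the multiple of $h_t$ with $h^2=1$, and define
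$$u_P=\frac{a_P}{\sqrt{Rt}}+\sqrt t\,b_P,\qquad s_P=R^{-1/2}=O(t).$$
By \eqref{sizes}, $N_t(u_P)=O(t)$. Thus $|u_P|_h^2=O(1)$, and also $s_P\,\lambda\cdot h=O(1)$. By Lemma \ref{lorentz}(1) and \eqref{sizes}, $\|\zeta(a_P)\|=O(\sqrt{\beta R})$ and $\|\zeta(b_P)\|=O(\sqrt\beta/t)$. The mixed terms cancel in
$$\zeta(u_P)-s_P\zeta(v_P)=\Big(\frac1{Rt}-s_P\Big)\zeta(a_P)+(t-s_P)\zeta(b_P),$$
so this difference has norm $O(\sqrt\beta)$. Hence \eqref{hyp} holds with $L=O(1)$ and $\eta=O(\sqrt\beta)$.

Fix $P\in T$. By Corollary \ref{gap}, all but at most $c_2+c_3$ points $P'\in T$ satisfy
$$|\hat v_P-\hat v_{P'}|_\lambda>\alpha\qquad\text{and}\qquad|v_P-v_{P'}|_x^2\ge c_1.$$
By \eqref{sizes}, $|a_P/\sqrt R-\hat v_P|_\lambda\le O(\sqrt\beta)+\alpha/8$ and $|b_P-v_P|_x=O(\sqrt\beta)$, and similarly for $P'$. So for small $\beta$, the $E^-$ and $E^+$ components of $u=u_P-u_{P'}$ give
$$|u|_\lambda^2\ge\alpha^2/4t,\qquad|u|_x^2\ge c_1t/4 .$$
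Lemma \ref{ends} then gives $\theta(u)^2\ge\alpha^2c_1/16C_0-O(\beta)\ge\alpha^2c_1/32C_0$. This bound and $L$ are independent of $\beta$. So we may take $\beta$ small enough for Corollary \ref{criterion} to apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\beta$ such that Lemmas \ref{annulus} and \ref{chain} hold. Define subsets $\cP=T_0\supset T_1\supset\cdots$ by letting $T_{j+1}$ be a largest set of the form
$$\{P'\in T_j:\rho(P,P')\le t_{j+1}\},\qquad P\in T_j.$$
Then $T_j$ has diameter at most $2t_j$. For large $j$ it consists of a single point, which we take as $P_*$. We have the two inequalities
$$|T_j|\le\exp(Cn^{5/6})\,|T_{j+1}|,\qquad|T_j|\le|T_{j+1}|+|\cA_j|.$$
The first follows from Proposition \ref{doubling}. The second holds because $P_*$ was one of the candidates for $P$.

Call $j$ {\em heavy} if $n_j>n^{11/12}$. Each eigenvalue is counted in boundedly many $n_j$, so $\sum n_j=O(n)$ and there are $O(n^{1/12})$ heavy indices. We use the first inequality for these and the second for all the others:
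$$|\cP|\le\exp\big(O(n^{11/12})\big)\Big(1+\sum_{j\text{ not heavy}}|\cA_j|\Big).$$
There are $O(n)$ indices with $0<n_j\le n^{11/12}$, and each contributes $\exp(O(n^{11/12}))$ by Lemma \ref{annulus}. The indices with $n_j=0$ form $O(n)$ sets of consecutive integers. A point lies in at most two of the $\cA_j$, so each such set contributes $\exp(O(n^{5/6}))$ by Lemma \ref{chain}. Therefore $|\cP|\le\exp(O(n^{11/12}))$, where $n=r+1$ and the constant depends only on $g$.
\end{proof}

\section{Questions}\label{questions}

Three problems are left open.

\begin{ques}
For a very general curve, is the number of points in a subgroup of rank $r$ bounded by a polynomial in $r$?
\end{ques}

The generality of $X$ was used only to find the family in Lemma \ref{family}. For other curves, the Jacobian will usually degenerate along a divisor of the base.

\begin{ques}
Does a subexponential bound hold for every curve of genus $g\ge2$ which cannot be defined over a field of transcendence degree at most one? In particular, does it hold for a very general curve of genus two?
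\end{ques}

For a curve over $\overline\QQ$ there is no surface on which to apply the Hodge--Riemann relations.

\begin{ques}
Is there a curve over $\overline\QQ$ with exponentially many points in a sequence of subgroups of growing rank?
\end{ques}

\end{document}
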